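\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\En}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hb}{\widehat\beta}
\newcommand{\hl}{\widehat\lambda}
\newcommand{\hu}{\widehat u}
\newcommand{\hv}{\widehat v}
\newcommand{\hw}{\widehat w}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\SE}{\mathrm{SE}}
\newcommand{\CV}{\mathrm{CV}}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{On Inference with the Cross-Validated Lasso:\\ One Sparse Regression Is Enough}
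\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Lasso tuned by ordinary $K$-fold cross-validation yields valid inference at the optimal sparsity boundary, with no cross-fitting and no adjustment of the penalty. Two variables are regressed on $p$ covariates by the cross-validated Lasso, using the same $n$ observations. Under the null hypothesis, the studentized covariance of the residuals is asymptotically standard normal as soon as \emph{one} of the two regressions is $s$-sparse with $s\log p=o(\sqrt n)$. We need not know which one. The other regression may be dense, nonlinear, and impossible to estimate consistently, and the errors may be heteroskedastic with only four moments. The result gives confidence sets in partially linear and instrumental variable models, and its proof also validates the cross-validated debiased Lasso without sparsity of the precision matrix. The main tool is a model-free property of cross-validation: for well-conditioned sub-Gaussian covariates and any nondegenerate outcome with four moments, the Lasso residuals have sample correlation $O(\sqrt{\log p/n})$ with every covariate. In contrast, the one-standard-error rule invalidates the test even when there is a single confounder.

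\medskip\noindent\emph{Keywords:} cross-validation, Lasso, high-dimensional inference, double robustness, misspecification.
\end{abstract}

\section{Introduction}

The Lasso \cite{T96} is often a first step towards a test or a confidence interval. The double Lasso \cite{BCH14,CHS15} and the debiased Lasso \cite{ZZ14,GBRD14,JM14} remove the effect of many controls from an outcome and from a variable of interest, and then work with the residuals. Their theory assumes penalties calibrated to the noise level, whereas users commonly choose the penalties by cross-validation. Chetverikov, Liao and Chernozhukov \cite{CLC21} proved that the cross-validated Lasso estimates a sparse regression at nearly the optimal rate. This paper takes up the question to which their result leads: can the cross-validated Lasso be used for inference, and is anything lost relative to a penalty prescribed by theory?

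We observe a random sample $(U_i,Z_i,X_i)_{i=1}^n$ from the distribution of $(U,Z,X)$, where $U$ and $Z$ are scalars and $X\in\R^p$. The distribution and the dimension $p$ may change with $n$, and $p$ may be far larger than $n$. We wish to test that $U$ and $Z$ are unrelated given $X$. The leading example is the model
\begin{equation}\label{eq:model}
Y=\theta D+U,
\end{equation}
where $Z$ is the treatment $D$ or an instrument for it, and $U=Y-\theta D$ is computed at a hypothesized value of $\theta$. Let $\hu_i$ and $\hv_i$ be the residuals from the cross-validated Lasso regressions of $U$ on $X$ and of $Z$ on $X$, and let
\begin{equation}\label{eq:T}
T_n=\frac{\sum_{i=1}^n\hu_i\hv_i}{(\sum_{i=1}^n\hu_i^2\hv_i^2)^{1/2}}.
\end{equation}
Our main result, Theorem \ref{thm:main}, states that $T_n$ is asymptotically $N(0,1)$ under the null whenever one of the two regressions is linear and $s$-sparse with
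\begin{equation}\label{eq:boundary}
s\log p=o(\sqrt n).
\end{equation}
No model is imposed on the other regression. Condition \eqref{eq:boundary} is the boundary for root-$n$ inference by any method \cite{CG17,JM18}. If the other regression is even weakly sparse, the test is as powerful as one that knows both regression functions (Theorem \ref{thm:oracle}).

Earlier work falls into two groups. The first concerns cross-validation. The bounds in \cite{CLC21} can be inserted into the usual analysis of the double Lasso, but they then require both regressions to be sparse, with extra powers of $\log p$ in \eqref{eq:boundary} and with smooth noise. Risk consistency is studied in \cite{HM17}, and proportional Gaussian designs in \cite{MM21}. In \cite{CS21}, cross-validation is used only to calibrate a different penalty, and \cite{K26} obtains a prediction stability property for randomized experiments. The survey \cite{C24} treats tuning from the point of view of estimation only.

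The second group concerns inference with prescribed penalties. Cross-fitting \cite{DML18} requires the product of the two estimation errors to be $o(n^{-1/2})$. That only the smaller of the two sparsity levels matters was shown for Gaussian designs in \cite{JM18,BZ22} and under approximate sparsity in \cite{BCNZ19}. One regression is allowed to be dense or misspecified in \cite{ZB18,BFZ22,SB23}. The closest paper is that of Shah and B\"uhlmann \cite{SB23}, who correlate square-root Lasso residuals. The statistic \eqref{eq:T} is the generalized covariance measure of \cite{SP20}. The idea of bounding its bias through the first-order conditions of the misspecified Lasso is taken from \cite{ZZ14,ZB18,SB23}. To our knowledge, no result in this group allows the penalty of the unrestricted regression to be chosen by cross-validation.

The obstacle is that these arguments need the residuals of the unrestricted regression to be nearly orthogonal to every covariate. A prescribed penalty enforces this by construction. Cross-validation aims at prediction, and existing analyses of it compare the fit with a sparse or consistently estimable target. Here there is no such target. The excess prediction error may be of order one, while a penalty that is too large may raise it by only a little more than $\log p/n$. We show that cross-validation detects this difference (Theorem \ref{thm:balance}). The proof compares every candidate, fold by fold, with a Lasso computed in the population.

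Section \ref{sec:cv} defines the procedures and Section \ref{sec:cond} lists the assumptions. Section \ref{sec:main} contains the results on inference, and Section \ref{sec:general} the bounds on which they rest. The proofs occupy Sections \ref{sec:pf-main}--\ref{sec:tech}.

\medskip\noindent\textbf{Notation.} Put $\lambda_n=\sqrt{\log p/n}$ and $\Sigma=\E[XX']$. For $I\subset\{1,\dots,n\}$, let $\En_I$ be the average over $i\in I$, and let $\hS_I=\En_I[XX']$. For $h\in\R^p$, let $\|h\|_I=(h'\hS_Ih)^{1/2}$ and $\|h\|_\Sigma=(h'\Sigma h)^{1/2}$, and let $h_T$ be the restriction of $h$ to $T\subset\{1,\dots,p\}$. The full sample is $N=\{1,\dots,n\}$. The norms $\|\cdot\|_1$, $\|\cdot\|_2$, $\|\cdot\|_\infty$ are the usual ones, and $\|\cdot\|_{\psi_2}$ is the sub-Gaussian norm. We abbreviate ``with probability tending to one'' to w.h.p.

\section{Cross-Validation}\label{sec:cv}

Let $W$ be a generic scalar outcome, and put $Q_I(b)=\En_I[(W-X'b)^2]$. The Lasso on the sample $I$ is
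\[
\hb_I(\lambda)\in\argmin_{b\in\R^p}\ \bigl\{Q_I(b)+2\lambda\|b\|_1\bigr\}.
\]
If there are several solutions, we take a sparsest one, which has at most $n$ nonzero entries \cite{T13}. Fix an integer $K\ge2$ and a nonrandom partition $I_1,\dots,I_K$ of $N$, and write $J_k=N\setminus I_k$. Given a candidate set $\Lambda_n$, let
\[
\CV(\lambda)=\sum_{k=1}^K\frac{|I_k|}{n}\,Q_{I_k}\bigl(\hb_{J_k}(\lambda)\bigr),\qquad
\hl\in\argmin_{\lambda\in\Lambda_n}\CV(\lambda).
\]
All ties are broken by fixed rules. The \emph{cross-validated Lasso} of $W$ on $X$ is the full-sample refit $\hb=\hb_N(\hl)$, and its \emph{residuals} are $\hw_i=W_i-X_i'\hb$. We write $\hw=(\hw_1,\dots,\hw_n)'$. In \eqref{eq:T}, the procedure is run separately for $W=U$ and $W=Z$.

\section{Regularity Conditions}\label{sec:cond}

Fix constants $c_1,a\in(0,1)$ and $C_1\ge1$. The letters $c$ and $C$ denote positive constants that depend only on $c_1$, $C_1$, $a$ and $K$, and may change between occurrences.

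\begin{assumption}[Covariates]\label{as:cov}
The eigenvalues of $\Sigma$ lie in $[c_1,C_1]$, and $\|X'\delta\|_{\psi_2}\le C_1\|\delta\|_2$ for all $\delta\in\R^p$.
\end{assumption}

The covariates may be correlated, may be discrete, and may include a constant. No sparsity of $\Sigma$ or $\Sigma^{-1}$ is required. The assumption is common in work on debiasing, but it is stronger than the moment conditions on $X$ in \cite{CLC21}.

\begin{assumption}[Growth condition]\label{as:growth}
We have $p\ge n^{c_1}$ and $\log^8p=o(n)$.
\end{assumption}

\begin{assumption}[Candidate set]\label{as:grid}
We have $\Lambda_n=\{C_1a^l:\ l=0,1,\dots;\ C_1a^l\ge\underline\lambda_n\}$, where $\underline\lambda_n$ is nonrandom and $c_1n^{-2/3}\le\underline\lambda_n\le C_1\lambda_n$.
\end{assumption}

Thus the search may run from a constant down to values that are smaller than $\lambda_n$ by a power of $n$. It covers both the empty model and nearly interpolating fits. The grid in \cite{CLC21} extends further, to order $1/n$.

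\begin{assumption}[Dataset partition]\label{as:folds}
We have $|I_k|\ge c_1n$ for all $k$.
\end{assumption}

We need two definitions. An outcome $W$ is \emph{regular} if
\[
\E[W^4]\le C_1\quad\text{and}\quad\min_{b\in\R^p}\E[(W-X'b)^2]\ge c_1.
\]
This places no restriction on the form of $\E[W\mid X]$. Next, let $V$ be a random vector that contains $X$. We say that $W$ \emph{has an $s$-sparse regression given $V$} if $W=X'\gamma+v$, where almost surely
\[
\E[v\mid V]=0,\qquad \E[v^2\mid V]\ge c_1,\qquad \E[v^4\mid V]\le C_1,
\]
and where
\begin{equation}\label{eq:capped}
1+\sum_{j=1}^p\min\bigl(|\gamma_j|/\lambda_n,\,1\bigr)\le s\le p^{1-c_1}.
\end{equation}
The sum in \eqref{eq:capped} is the measure of approximate sparsity used in \cite{ZZ14}. It is at most the number of nonzero coefficients. The upper bound on $s$ follows from \eqref{eq:boundary} when $p\ge n$ and $c_1\le1/2$. A sparse regression given $V$ is also a sparse regression given $X$.

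\begin{assumption}[One sparse regression]\label{as:one}
Both $U$ and $Z$ are regular. For some $s$ with $s\log p=o(\sqrt n)$, either (i) $Z$ has an $s$-sparse regression given $(U,X)$, or (ii) $U$ has an $s$-sparse regression given $(Z,X)$.
\end{assumption}

Assumption \ref{as:one} includes the null hypothesis. For example, it holds if $U$ and $Z$ are regular and independent given $X$, and one of them has an $s$-sparse regression given $X$ satisfying \eqref{eq:boundary}.

\section{Main Results}\label{sec:main}

All limits below hold along every sequence of distributions that satisfies the assumptions. In this sense they are uniform.

\begin{theorem}[Validity under one sparse regression]\label{thm:main}
Under Assumptions \ref{as:cov}--\ref{as:one}, $T_n\to N(0,1)$ in distribution.
\end{theorem}

In the model \eqref{eq:model}, let $T_n(t)$ be the statistic \eqref{eq:T} computed from $Y-tD$ and $Z$, with cross-validation rerun for each $t$. Let $z_\alpha$ be the $(1-\alpha/2)$ quantile of $N(0,1)$. Applying the theorem at $t=\theta$ gives a confidence set of the Anderson--Rubin type.

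\begin{corollary}[Confidence sets]\label{cor:cs}
If Assumptions \ref{as:cov}--\ref{as:one} hold with $U=Y-\theta D$, then
\[
\P\bigl(\theta\in\{t:\ |T_n(t)|\le z_\alpha\}\bigr)\to1-\alpha.
\]
\end{corollary}

\begin{remark}[Scope]
Take $Z=D$, and suppose that the treatment is independent of $U$ given $X$. Coverage is then correct if the outcome equation is sparse, whatever the assignment mechanism. It is also correct if the treatment equation is sparse, whatever the outcome equation. In a randomized experiment with a constant effect and an intercept in $X$, the second case applies with $s=2$. When $Z$ is an instrument, nothing is assumed about its strength.
\end{remark}

\begin{remark}[Optimality of the sparsity condition]
Suppose that $\sqrt n/\log p\ll s\ll n/\log p$ and $s\le p^{1/2-c}$. Then no uniformly valid confidence interval has length $O(n^{-1/2})$, even if the data are Gaussian and both regressions are $s$-sparse; see \cite{CG17} and \cite[Section 4]{JM18}. So cross-validation attains the boundary without a logarithmic loss. For sparsity levels $s$ and $s'$, the product condition $ss'\log^2p=o(n)$ of \cite{DML18} implies \eqref{eq:boundary} for $\min(s,s')$, and is much more restrictive.
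\end{remark}

Theorem \ref{thm:main} concerns size. Our statement about power requires some sparsity of the second regression, but allows it to be almost linear in $n$.

\begin{theorem}[Equivalence to the oracle test]\label{thm:oracle}
Suppose that Assumptions \ref{as:cov}--\ref{as:one} hold with case (i) and error $v$. Suppose also that $U$ has an $s'$-sparse regression given $X$ with error $u$, where $s'\log^2p=o(n)$. Then
\[
T_n=\frac{\sum_{i=1}^nu_iv_i}{(n\E[u^2v^2])^{1/2}}+o_P(1).
\]
The same holds with the roles of $U$ and $Z$ exchanged.
\end{theorem}

The remainder is also $o_P(1)$ under every contiguous sequence of alternatives. Hence the test has the same local power as the infeasible test based on the true errors.

We turn to the debiased Lasso in the linear model $Y=\theta D+X'\beta+\varepsilon$. Let $\widehat\theta$ be the coefficient of $D$ in the cross-validated Lasso of $Y$ on $(D,X)$, and let $\widehat\varepsilon_i$ be its residuals. Let $\hl_D$ and $\hv_i$ be the penalty and the residuals of the cross-validated Lasso of $D$ on $X$. Put
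\[
\check\theta=\widehat\theta+\frac{\sum_i\hv_i\widehat\varepsilon_i}{\sum_i\hv_iD_i},\qquad
\widehat\sigma=\frac{(\sum_i\hv_i^2\widehat\varepsilon_i^2)^{1/2}}{\sum_i\hv_iD_i}.
\]

\begin{theorem}[Cross-validated debiased Lasso]\label{thm:debias}
Suppose that Assumptions \ref{as:cov}--\ref{as:folds} hold with $(D,X)$ as the vector of covariates. Suppose that, relative to these covariates, $Y$ is regular and has an $s$-sparse regression given $(D,X)$ with error $\varepsilon$, where $s\log p=o(\sqrt n)$. Then
\[
(\check\theta-\theta)/\widehat\sigma\to N(0,1)\ \text{ in distribution},\qquad
\widehat\sigma=O_P\bigl(n^{-1/2}(1+\lambda_n/\hl_D)\bigr).
\]
\end{theorem}

The regression of $D$ on $X$ is again unrestricted. The interval has length $O_P(n^{-1/2})$ if $\underline\lambda_n$ is any fixed positive multiple of $\lambda_n$, however small. By Proposition \ref{prop:l1} below, it also has this length for every allowed grid if $D$ has an $s'$-sparse regression given $X$ with $s'\log^2p=o(n)$.

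These results depend on minimizing $\CV$. A popular alternative is the one-standard-error rule, which is the default for prediction in \texttt{glmnet} \cite{FHT10}. For folds of equal size, it uses the largest $\lambda\in\Lambda_n$ with $\CV(\lambda)\le\CV(\hl)+\SE$, where
\[
\SE^2=\frac1{K(K-1)}\sum_{k=1}^K\bigl(Q_{I_k}(\hb_{J_k}(\hl))-\CV(\hl)\bigr)^2.
\]

\begin{proposition}[Failure of the one-standard-error rule]\label{prop:1se}
Let $X\sim N(0,I_p)$ have first coordinate $F$. Let $U=F+u$ and $Z=F+v$, where $u$ and $v$ are $N(0,1)$ and $u,v,X$ are independent. Suppose that Assumptions \ref{as:growth} and \ref{as:grid} hold and that the folds have equal size. If both penalties are chosen by the one-standard-error rule, then for every $z\in\R$,
\[
\liminf_{n\to\infty}\P(T_n>z)\ \ge\ \P\bigl(G+a^2\sqrt{2\rho_1\rho_2}>z\bigr).
\]
Here $G,\rho_1,\rho_2$ are independent, $G\sim N(0,1)$, and $\rho_l\ge0$ with $(K-1)\rho_l^2\sim\chi^2_{K-1}$.
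\end{proposition}

For a fine grid and many folds the shift is close to $\sqrt2$. A nominal $5\%$ two-sided test then rejects a true null about $29\%$ of the time, and the distortion does not vanish as $n$ grows.

\section{General Bounds for the Cross-Validated Lasso}\label{sec:general}

The first result of this section assumes no model for the outcome.

\begin{theorem}[Model-free orthogonality of the residuals]\label{thm:balance}
Suppose that Assumptions \ref{as:cov}--\ref{as:folds} hold and that $W$ is regular.
\begin{enumerate}
\item[(a)] W.h.p., either $\hl\le C\lambda_n$, or $\|\En_N[XW]\|_\infty\le C\lambda_n$ and $\hb=0$.
\item[(b)] W.h.p.,
\[
\Bigl\|\sum_{i=1}^nX_i\hw_i\Bigr\|_\infty\le C\sqrt{\log p}\;\|\hw\|_2
\qquad\text{and}\qquad
\|\hw\|_2\ge\frac{c\sqrt n}{1+\lambda_n/\hl}.
\]
\item[(c)] $\|\hw\|_\infty/\|\hw\|_2\to0$ in probability.
\end{enumerate}
\end{theorem}

Part (a) says that cross-validation never over-penalizes. By part (b), the residuals are as close to orthogonal to the covariates as pure noise would be, up to a constant factor. Part (c) supplies the Lindeberg condition, so no assumption on the residuals is needed in Section \ref{sec:main}.

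For the sparse regression we need an auxiliary $L^1$ bound without the additional logarithmic factors of \cite{CLC21}.

\begin{proposition}[Bounds for a sparse regression]\label{prop:l1}
Suppose that Assumptions \ref{as:cov}--\ref{as:folds} hold. Suppose that $W$ is regular and has an $s$-sparse regression given $X$ with coefficient $\gamma$, where $s\log^2p=o(n)$. Then $\hl\ge c\lambda_n$ w.h.p., and
\[
\|\hb-\gamma\|_N^2+\lambda_n\|\hb-\gamma\|_1=O_P(s\lambda_n^2).
\]
\end{proposition}

The proof uses two known ideas. A Lasso with small error cannot have a penalty far below the upper order statistics of the score \cite{B18}. The usual cone argument also tolerates $O(s)$ coordinates of the score above the penalty \cite{SZ13}. The margin required by the cone argument comes from the fact that the penalty is chosen on samples smaller than the one used for the refit.

\section{Proofs for Section \ref{sec:main}}\label{sec:pf-main}

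\subsection{A preliminary lemma}

\begin{lemma}\label{lem:clt}
Given a $\sigma$-field $\mathcal F_n$, let $v_1,\dots,v_n$ be independent and centered, with variances $\sigma_i^2\ge c_1$ and fourth moments at most $C_1$. Let $w\in\R^n$ be $\mathcal F_n$-measurable, with $w\ne0$ w.h.p.\ and $\|w\|_\infty/\|w\|_2=o_P(1)$. Suppose that $\max_i|\hv_i-v_i|=o_P(1)$ and $R_n=o_P(\|w\|_2)$. Then, with $\omega^2=\sum_iw_i^2\sigma_i^2$,
\[
\frac{\sum_iw_i^2\hv_i^2}{\omega^2}\to1\ \text{ in probability},\qquad
\frac{\sum_iw_iv_i+R_n}{(\sum_iw_i^2\hv_i^2)^{1/2}}\to N(0,1)\ \text{ in distribution}.
\]
\end{lemma}

\begin{proof}
We have $c\|w\|_2\le\omega\le C\|w\|_2$. By the Berry--Esseen theorem, the conditional law of $\sum_iw_iv_i/\omega$ is within $C\|w\|_\infty/\|w\|_2$ of $N(0,1)$ in Kolmogorov distance. The variable $\sum_iw_i^2v_i^2/\omega^2$ has conditional mean one and conditional variance at most $C\|w\|_\infty^2/\|w\|_2^2$. Finally, $(\sum_iw_i^2\hv_i^2)^{1/2}$ and $(\sum_iw_i^2v_i^2)^{1/2}$ differ by at most $\|w\|_2\max_i|\hv_i-v_i|$. Slutsky's lemma gives both claims.
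\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By symmetry, and by passing to subsequences, we may assume case (i). Let $h$ be the estimation error of the cross-validated Lasso of $Z$ on $X$, so that $\hv_i=v_i-X_i'h$. Proposition \ref{prop:l1} gives $\|h\|_1=O_P(s\lambda_n)$. Write
\[
\sum_i\hu_i\hv_i=\sum_i\hu_iv_i+R_n,\qquad R_n=-h'\sum_iX_i\hu_i.
\]
By Theorem \ref{thm:balance}(b) with $W=U$, w.h.p.,
\begin{equation}\label{eq:Rn}
|R_n|\le C\sqrt{\log p}\,\|\hu\|_2\|h\|_1=\|\hu\|_2\,O_P(s\log p/\sqrt n)=o_P(\|\hu\|_2).
\end{equation}
Since $\max_i\|X_i\|_\infty=O_P(\sqrt{\log p})$, we also have
\[
\max_i|\hv_i-v_i|=O_P(s\log p/\sqrt n)=o_P(1).
\]
The vector $\hu$, including the choice of its penalty, is a function of $(U_i,X_i)_{i=1}^n$. Let $\mathcal F_n$ be generated by these variables. By Assumption \ref{as:one}(i) and Theorem \ref{thm:balance}(c), Lemma \ref{lem:clt} applies with $w=\hu$. \qed

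\subsection{Proof of Theorem \ref{thm:oracle}}

Proposition \ref{prop:l1} with $W=U$ gives $\sum_i(\hu_i-u_i)^2=o_P(n)$. The differences $\hu_i-u_i$ are $\mathcal F_n$-measurable, so Chebyshev's inequality, applied conditionally, gives $\sum_i(\hu_i-u_i)v_i=o_P(\sqrt n)$. By \eqref{eq:Rn}, the numerator of $T_n$ equals $\sum_iu_iv_i+o_P(\sqrt n)$. The conditional variances $\sigma_i^2$ are bounded and $\E[u^4]\le C_1$, so
\[
\frac{\omega^2}{n}=\frac1n\sum_iu_i^2\sigma_i^2+o_P(1)=\E[u^2v^2]+o_P(1).
\]
Since $\E[u^2v^2]\ge c_1^2$, the first claim of Lemma \ref{lem:clt} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:debias}}

By Assumption \ref{as:cov} for $(D,X)$, the outcome $D$ is regular relative to $X$, after enlarging $C_1$. So Theorem \ref{thm:balance} applies to $\hv$. By \eqref{eq:kkt} below, $\sum_i\hv_iD_i\ge\|\hv\|_2^2$, which is positive w.h.p. Let $h$ be the estimation error in the coefficients of $X$ in the Lasso of $Y$ on $(D,X)$. Proposition \ref{prop:l1} gives $|\widehat\theta-\theta|+\|h\|_1=O_P(s\lambda_n)$, and direct substitution gives
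\[
(\check\theta-\theta)\sum_i\hv_iD_i=\sum_i\hv_i\varepsilon_i-h'\sum_iX_i\hv_i.
\]
As in the proof of Theorem \ref{thm:main}, the last term is $o_P(\|\hv\|_2)$ and $\max_i|\widehat\varepsilon_i-\varepsilon_i|=o_P(1)$. Apply Lemma \ref{lem:clt} to the errors $\varepsilon_i$, with $w=\hv$ and $\mathcal F_n$ generated by $(D_i,X_i)_{i=1}^n$. This gives the normal limit and $\widehat\sigma=O_P(1/\|\hv\|_2)$. The bound on $\widehat\sigma$ now follows from Theorem \ref{thm:balance}(b). \qed

\subsection{Proof of Proposition \ref{prop:1se}}

Consider the regression of $U$ on $X$, and denote its standard error by $\SE_U$. By \eqref{eq:holdout} and \eqref{eq:subrate} below, with $s=2$,
\[
Q_{I_k}(\hb_{J_k}(\hl))=\En_{I_k}[u^2]+O_P(\lambda_n^2),\qquad\text{and}\qquad\lambda_n^2=o(n^{-1/2}).
\]
The same holds for $Z$. The variables $uv$, $u^2-1$ and $v^2-1$ are uncorrelated, with variances $1$, $2$ and $2$. The central limit theorem, applied within each fold, therefore gives
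\begin{equation}\label{eq:joint}
\sqrt n\,\bigl(\En_N[uv],\ \SE_U,\ \SE_Z\bigr)\to\bigl(G,\ \sqrt2\rho_1,\ \sqrt2\rho_2\bigr)\quad\text{in distribution}.
\end{equation}

Let $I$ be $N$ or one of the $J_k$, and let $\lambda\ge A\lambda_n$ for a large constant $A$. W.h.p., the Lasso of $U$ on $F$ alone has residuals $u_i+tF_i$, where
\[
t=\min\bigl\{1,\ (\lambda-\En_I[Fu])/\En_I[F^2]\bigr\}=\min(\lambda,1)(1+o_P(1))
\]
uniformly in $\lambda$. By Lemma \ref{lem:score}, the average over $I$ of the product of these residuals with any other covariate is at most $C\lambda_n<\lambda$ in absolute value. So this fit is the unique Lasso solution on all $p$ covariates. It follows that, uniformly in $\lambda\ge A\lambda_n$,
\[
\CV(\lambda)-\CV(\hl)=\min(\lambda,1)^2(1+o_P(1))+O_P(\lambda_n^2).
\]
By \eqref{eq:joint}, $\SE_U$ is of exact order $n^{-1/2}$ in probability. The selected penalty therefore lies between $a\sqrt{\SE_U}\,(1+o_P(1))$ and $\sqrt{\SE_U}\,(1+o_P(1))$.

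Thus $\hu_i=u_i+t_UF_i$, where $t_U$ obeys the same two bounds, and similarly $\hv_i=v_i+t_ZF_i$. In particular, $t_U$ and $t_Z$ are $O_P(n^{-1/4})$. Hence $\En_N[\hu^2\hv^2]\to1$ in probability, and
\[
T_n=\sqrt n\,\En_N[uv]+\sqrt n\,t_Ut_Z+o_P(1)\ge\sqrt n\,\En_N[uv]+a^2\sqrt{n\,\SE_U\SE_Z}+o_P(1).
\]
The claim follows from \eqref{eq:joint}. \qed

\section{Proofs for Section \ref{sec:general}}\label{sec:pf-general}

Let $\mathcal I$ consist of $N$ and all the sets $I_k$ and $J_k$. Each has at least $c_1n$ elements. Put $Q(b)=\E[(W-X'b)^2]$. Throughout, we work on the event of Lemma \ref{lem:gram}.

We use three elementary facts. If $b$ minimizes $Q_I(b)+2\lambda\|b\|_1$ and $r=W-X'b$, then
\begin{gather}
\|\En_I[Xr]\|_\infty\le\lambda,\qquad \En_I[Xr]_j=\lambda\,\mathrm{sign}(b_j)\ \text{ whenever }b_j\ne0,\label{eq:kkt}\\
\En_I[W^2]=\En_I[r^2]+\|b\|_I^2+2\lambda\|b\|_1,\label{eq:pyth}\\
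Q_I(\tilde b)-Q_I(b)\ge\|\tilde b-b\|_I^2+2\lambda(\|b\|_1-\|\tilde b\|_1)\quad\text{for all }\tilde b\in\R^p.\label{eq:two}
\end{gather}
The first line is the first-order condition, and the other two follow from it by expanding squares. All three also hold in the population, with $\E$, $Q$ and $\|\cdot\|_\Sigma$.

\subsection{Proof of Theorem \ref{thm:balance}}

Steps 1--4 prove part (a). In these steps, $A\ge2$ is a sufficiently large constant, and the constants $C$ do not depend on $A$.

\medskip\noindent\textbf{Step 1: a population benchmark.} Let $\beta_0$ minimize $Q(b)+2A^2\lambda_n\|b\|_1$. Put $e=W-X'\beta_0$, $g=\E[Xe]$ and $g_I=\En_I[Xe]$. By \eqref{eq:pyth}, $\|\beta_0\|_\Sigma\le C$ and $\lambda_n\|\beta_0\|_1\le C$, so $\E[e^4]\le C$. By Lemma \ref{lem:score} and Chebyshev's inequality, w.h.p.,
\begin{equation}\label{eq:event}
\|g_I-g\|_\infty\le C\lambda_n\quad\text{and}\quad\En_I[W^2]\le C\qquad\text{for all }I\in\mathcal I.
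\end{equation}
The rest of the proof of (a) is deterministic on this event.

Let $b=\hb_{J_k}(\lambda)$ for some $k$ and some $\lambda\ge\lambda_n$, and put $h=b-\beta_0$. By \eqref{eq:pyth} and \eqref{eq:gram}, the quantities $\lambda_n\|h\|_1$, $\|h\|_\Sigma$ and $\|h\|_I$, $I\in\mathcal I$, are all at most $C$. Hence \eqref{eq:gram} gives $|\,\|h\|_I^2-\|h\|_\Sigma^2\,|\le C\lambda_n\|h\|_1$. Since $Q_I(b)-Q_I(\beta_0)=\|h\|_I^2-2g_I'h$, and likewise in the population,
\begin{equation}\label{eq:transfer}
\bigl|\{Q_I(b)-Q_I(\beta_0)\}-\{Q(b)-Q(\beta_0)\}\bigr|\le C\lambda_n\|h\|_1\qquad\text{for all }I\in\mathcal I.
\end{equation}

\medskip\noindent\textbf{Step 2: comparing $L^1$ norms.} Let $(b^\circ,b^*)$ be either $(b,\beta_0)$ or $(\beta_0,b)$, and let $S$ be the support of $b^\circ$. Suppose that $|(\hS_{J_k}h)_j|\ge t$ for all $j\in S$, where $t\ge A\lambda_n$. We claim that
\begin{equation}\label{eq:l1gap}
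\|b^*\|_1-\|b^\circ\|_1\ge\tfrac12\|h\|_1-C\mu^2/t,\qquad\text{where }\mu=\min(\|h\|_{J_k},\|h\|_\Sigma).
\end{equation}
By \eqref{eq:sparse-op}, $t\sqrt{|S|}\le C(1+\lambda_n\sqrt{|S|})\|h\|_{J_k}$. As $\|h\|_{J_k}\le C$ and $A$ is large, this gives $\sqrt{|S|}\le C\|h\|_{J_k}/t$. Using \eqref{eq:gram} and $\mu\le C$, we get
\[
\|h_S\|_1\le\sqrt{|S|}\,\|h\|_2\le\frac{C\|h\|_{J_k}\|h\|_\Sigma}{t}\le\frac{C\mu(\mu+\lambda_n\|h\|_1)}{t}\le\frac{C\mu^2}{t}+\frac CA\|h\|_1.
\]
Since $\|b^*\|_1-\|b^\circ\|_1\ge\|h\|_1-2\|h_S\|_1$, the claim follows.

\medskip\noindent\textbf{Step 3: one candidate does at least as well as the benchmark on every fold.} For large $n$, there is $\lambda_1\in\Lambda_n\cap[A\lambda_n,A\lambda_n/a]$. Take $b=\hb_{J_k}(\lambda_1)$. By \eqref{eq:kkt}, $\|g_{J_k}-\hS_{J_k}h\|_\infty\le\lambda_1$, while $|g_j|=A^2\lambda_n$ on the support of $\beta_0$. So Step 2 applies with $b^\circ=\beta_0$ and $t=A^2\lambda_n/2$. By \eqref{eq:two} and \eqref{eq:l1gap},
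\begin{align*}
Q_{J_k}(\beta_0)-Q_{J_k}(b)&\ge\|h\|_{J_k}^2+2\lambda_1(\|b\|_1-\|\beta_0\|_1)\\
&\ge(1-C/A)\|h\|_{J_k}^2+A\lambda_n\|h\|_1\ \ge\ A\lambda_n\|h\|_1.
\end{align*}
Applying \eqref{eq:transfer} to $J_k$ and to $I_k$ gives $Q_{I_k}(\beta_0)-Q_{I_k}(b)\ge(A-C)\lambda_n\|h\|_1\ge0$. Averaging over $k$,
\begin{equation}\label{eq:good}
\CV(\hl)\le\CV(\lambda_1)\le Q_N(\beta_0).
\end{equation}

\medskip\noindent\textbf{Step 4: large penalties do worse than the benchmark on every fold.} Take $b=\hb_{J_k}(\lambda)$ with $\lambda\ge A^3\lambda_n$. For all $I\in\mathcal I$,
\begin{equation}\label{eq:gsmall}
\|g_I\|_\infty\le(A^2+C)\lambda_n\le A^3\lambda_n/2.
\end{equation}
On the support of $b$, \eqref{eq:kkt} gives $|(g_{J_k}-\hS_{J_k}h)_j|=\lambda$. So Step 2 applies with $b^\circ=b$ and $t=\lambda/2$. By the population version of \eqref{eq:two} and by \eqref{eq:l1gap},
\begin{align*}
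Q(b)-Q(\beta_0)&\ge\|h\|_\Sigma^2+2A^2\lambda_n(\|\beta_0\|_1-\|b\|_1)\\
&\ge(1-C/A)\|h\|_\Sigma^2+A^2\lambda_n\|h\|_1\ \ge\ A^2\lambda_n\|h\|_1.
\end{align*}
By \eqref{eq:transfer}, $Q_{I_k}(b)-Q_{I_k}(\beta_0)\ge(A^2-C)\lambda_n\|h\|_1$. This is strictly positive unless $b=\beta_0$.

Now suppose that $\hl\ge A^3\lambda_n$. Then \eqref{eq:good} forces $\hb_{J_k}(\hl)=\beta_0$ for every $k$. As $\|g_{J_k}\|_\infty<\hl$, condition \eqref{eq:kkt} implies $\beta_0=0$. Hence $\En_N[XW]=g_N$, and \eqref{eq:gsmall} gives $\|\En_N[XW]\|_\infty\le A^3\lambda_n/2$ and $\hb=0$. This proves (a).

\medskip\noindent\textbf{Step 5: proof of (b).} Let $\bar e$ be the residual from the population linear projection of $W$ on $X$. Then $\E[X\bar e]=0$, $\E[\bar e^4]\le C$ and $\E[\bar eW]=\E[\bar e^2]\ge c_1$. By Lemma \ref{lem:score} and Chebyshev's inequality, w.h.p.,
\[
\|\En_N[X\bar e]\|_\infty\le C\lambda_n,\qquad \En_N[\bar e^2]\le C,\qquad \En_N[\bar eW]\ge c_1/2.
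\]
Put $\varrho=\|\hw\|_2/\sqrt n$. By \eqref{eq:kkt} and \eqref{eq:pyth}, $\hl\|\hb\|_1=\En_N[\hw X'\hb]\le C\varrho$. Therefore
\[
c_1/2\le\En_N[\bar e\hw]+\En_N[X\bar e]'\hb\le C\varrho\,(1+\lambda_n/\hl),
\]
which is the second bound in (b). In particular, $\min(\hl,\lambda_n)\le C\lambda_n\varrho$. By (a) and \eqref{eq:kkt},
\[
\|\En_N[X\hw]\|_\infty\le\min(\hl,C\lambda_n)\le C\lambda_n\varrho,
\]
which is the first bound.

\medskip\noindent\textbf{Step 6: proof of (c).} For $i\in N$ and $\lambda\in\Lambda_n$, let $b^{(i)}(\lambda)$ minimize
\[
L_i(b)=\frac1n\sum_{l\ne i}(W_l-X_l'b)^2+2\lambda\|b\|_1,
\]
and choose it as a function of the observations other than the $i$th. The full-sample objective is $L_i(b)+(W_i-X_i'b)^2/n$. Comparing the two minimizers shows that
\[
|\hw_i|\le|W_i-X_i'b^{(i)}(\hl)|.
\]
If $i\in I_k$, then \eqref{eq:pyth} for $L_i$ and \eqref{eq:event} give $\|b^{(i)}(\lambda)\|_{J_k}\le C$ and $\|b^{(i)}(\lambda)\|_1\le C/\lambda$. By \eqref{eq:gram}, $\|b^{(i)}(\lambda)\|_\Sigma\le C(1+\lambda_n/\lambda)$.

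The vector $X_i$ is sub-Gaussian and independent of $b^{(i)}(\lambda)$. A union bound over the $O(n\log n)$ pairs $(i,\lambda)$ shows that, w.h.p., $|X_i'b^{(i)}(\lambda)|\le C\sqrt{\log n}\,\|b^{(i)}(\lambda)\|_\Sigma$ for all of them. Also, $\max_i|W_i|=O_P(n^{1/4})$. With $\kappa=1+\lambda_n/\hl$, part (b) now gives
\[
\frac{\|\hw\|_\infty}{\|\hw\|_2}=O_P\Bigl(\kappa n^{-1/4}+\kappa^2\sqrt{\log n/n}\Bigr).
\]
By Assumptions \ref{as:growth} and \ref{as:grid}, $\kappa\le Cn^{1/6}\sqrt{\log p}=o(n^{11/48})$. Both terms therefore tend to zero. \qed

\subsection{Proof of Proposition \ref{prop:l1}}

Write $W=X'\gamma+v$ and $\xi_I=\En_I[Xv]$. By Lemma \ref{lem:score}, w.h.p., $\|\xi_I\|_\infty\le C\lambda_n$ for all $I\in\mathcal I$. Let $S=\{j:|\gamma_j|>\lambda_n\}$. By \eqref{eq:capped}, $|S|\le s$ and $\|\gamma_{S^c}\|_1\le s\lambda_n$.

\medskip\noindent\textbf{Step 1: a cone argument.} Let $b$ be a Lasso solution on $I\in\mathcal I$ with a possibly random penalty $\lambda$, and put $h=b-\gamma$. Suppose that, w.h.p., $\lambda\le C\lambda_n$ and $|\xi_{I,j}|\le\lambda-c\lambda_n$ for all $j$ outside a set $T_0$ with $|T_0|=O_P(s)$. We claim that
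\begin{equation}\label{eq:cone}
\|h\|_I^2+\|h\|_\Sigma^2+\lambda_n\|h\|_1=O_P(s\lambda_n^2).
\end{equation}
Let $T=S\cup T_0$. By \eqref{eq:two} with $\tilde b=\gamma$,
\[
\|h\|_I^2\le\xi_I'h+\lambda(\|\gamma\|_1-\|b\|_1)\le\xi_I'h+\lambda\bigl(\|h_T\|_1-\|h_{T^c}\|_1+2s\lambda_n\bigr).
\]
Together with \eqref{eq:gram}, this gives
\[
\|h\|_I^2+c\lambda_n\|h\|_1\le C\lambda_n\|h_T\|_1+Cs\lambda_n^2\le C\lambda_n\sqrt{|T|}\,\bigl(\|h\|_I+\lambda_n\|h\|_1\bigr)+Cs\lambda_n^2.
\]
Since $\lambda_n\sqrt{|T|}=o_P(1)$, we obtain $\|h\|_I^2+\lambda_n\|h\|_1=O_P(s\lambda_n^2)$. The bound on $\|h\|_\Sigma$ then follows from \eqref{eq:gram}.

\medskip\noindent\textbf{Step 2: the subsample estimators.} Let $h_k(\lambda)=\hb_{J_k}(\lambda)-\gamma$. It is independent of the observations in $I_k$. For fixed $h\ne0$ and $x>0$, Chebyshev's inequality gives
\[
\P\bigl(|\xi_{I_k}'h|>x\|h\|_\Sigma\bigr)\le\frac{C}{nx^2},\qquad
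\P\bigl(|\,\|h\|_{I_k}^2-\|h\|_\Sigma^2\,|>\tfrac12\|h\|_\Sigma^2\bigr)\le\frac Cn.
\]
Apply these bounds conditionally to $h=h_k(\lambda)$, and take a union bound over the $O(\log n)$ pairs $(k,\lambda)$. As $\log n\le C\log p$, we obtain, uniformly in $k$ and $\lambda\in\Lambda_n$,
\begin{equation}\label{eq:holdout}
\tfrac14\|h_k(\lambda)\|_\Sigma^2-O_P(\lambda_n^2)\le Q_{I_k}(\hb_{J_k}(\lambda))-\En_{I_k}[v^2]\le2\|h_k(\lambda)\|_\Sigma^2+O_P(\lambda_n^2).
\end{equation}
Choose $\lambda_1\in\Lambda_n$ of order $\lambda_n$ and large enough for Step 1 to apply with $T_0=\emptyset$. Then $\|h_k(\lambda_1)\|_\Sigma^2=O_P(s\lambda_n^2)$ for each $k$. Since $\CV(\hl)\le\CV(\lambda_1)$, \eqref{eq:holdout} yields
\begin{equation}\label{eq:subrate}
\max_k\|h_k(\hl)\|_\Sigma^2=O_P(s\lambda_n^2).
\end{equation}

\medskip\noindent\textbf{Step 3: a lower bound on $\hl$.} Let $J=J_1$ and $h=h_1(\hl)$. The subsample estimator has at most $n$ nonzero entries, so $\|h\|_1\le\sqrt{n+s}\,\|h\|_2+s\lambda_n$. By \eqref{eq:gram} and \eqref{eq:subrate},
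\[
\|h\|_J=O_P\bigl(\lambda_n\sqrt{s\log p}\bigr)=o_P(1).
\]
Fix $\delta\in(0,1)$, and let $T=\{j:|\xi_{J,j}|>\hl+\delta\lambda_n\}$. By \eqref{eq:kkt}, $|(\hS_Jh)_j|\ge\delta\lambda_n$ for $j\in T$. Hence \eqref{eq:sparse-op} gives
\[
\delta\lambda_n\sqrt{|T|}\le C(1+\lambda_n\sqrt{|T|})\|h\|_J,
\]
and so $|T|=O_P(s\log p)$.

Let $\tau_n$ be as in Lemma \ref{lem:count}. By part (ii) of that lemma, w.h.p.\ at least $s\log^2p$ coordinates of $\xi_J$ exceed $(1-\delta)\tau_n/\sqrt{|J|}$ in absolute value. Therefore, w.h.p.,
\[
\hl+\delta\lambda_n\ge\frac{(1-\delta)\tau_n}{\sqrt{|J|}}\ge\frac{1-\delta}{\sqrt{1-c_1}}\cdot\frac{\tau_n}{\sqrt n}.
\]
Since $\tau_n/\sqrt n\ge c\lambda_n$, a sufficiently small $\delta$ gives $\hl\ge\tau_n/\sqrt n+c\lambda_n$ w.h.p.

\medskip\noindent\textbf{Step 4: the refit.} By Theorem \ref{thm:balance}(a), for every sufficiently large constant $\bar C$, w.h.p.\ $\hb$ is a full-sample Lasso solution with penalty $\lambda=\min(\hl,\bar C\lambda_n)$. As $\tau_n/\sqrt n\le C\lambda_n$, we can choose $\bar C$ so that $\lambda\ge\tau_n/\sqrt n+c\lambda_n$ w.h.p. By Lemma \ref{lem:count}(i), the set $T_0=\{j:|\xi_{N,j}|>\tau_n/\sqrt n\}$ has size $O_P(s)$. Step 1 with $I=N$ finishes the proof. \qed

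\section{Technical Lemmas}\label{sec:tech}

Assumptions \ref{as:cov}, \ref{as:growth} and \ref{as:folds} are in force in this section.

\begin{lemma}\label{lem:gram}
W.h.p., for all $I\in\mathcal I$, $h\in\R^p$ and $T\subset\{1,\dots,p\}$,
\begin{gather}
\bigl|\,\|h\|_I-\|h\|_\Sigma\,\bigr|\le C\lambda_n\|h\|_1,\label{eq:gram}\\
\|(\hS_Ih)_T\|_2\le C\bigl(1+\lambda_n\sqrt{|T|}\bigr)\|h\|_I.\label{eq:sparse-op}
\end{gather}
\end{lemma}

\begin{proof}
We use the matrix deviation inequality \cite{LMPV17}. Let $M$ have $m$ independent isotropic rows with sub-Gaussian norm at most $C$, and let $\mathcal T$ be a bounded set with Gaussian width $w(\mathcal T)$. Then, with probability at least $1-2e^{-x^2}$,
\[
\sup_{y\in\mathcal T}\bigl|\,\|My\|_2-\sqrt m\|y\|_2\,\bigr|\le C\Bigl(w(\mathcal T)+x\sup_{y\in\mathcal T}\|y\|_2\Bigr).
\]
Take the rows $\Sigma^{-1/2}X_i$, $i\in I$, the set $\mathcal T=\{\Sigma^{1/2}h:\|h\|_1\le1\}$, and $x=\sqrt{\log p}$. Then $w(\mathcal T)\le C\sqrt{\log p}$, and \eqref{eq:gram} follows by homogeneity.

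If $d$ is a unit vector supported on $T$, then $d'\hS_Ih\le\|d\|_I\|h\|_I$, and \eqref{eq:gram} gives $\|d\|_I\le C(1+\lambda_n\sqrt{|T|})$. This proves \eqref{eq:sparse-op}.
\end{proof}

\begin{lemma}\label{lem:score}
Let $(e_i,X_i)_{i=1}^n$ be i.i.d.\ with $\E[e^4]\le B$. Then, w.h.p., $\|\En_I[Xe]-\E[Xe]\|_\infty\le C_B\lambda_n$ for all $I\in\mathcal I$, where $C_B$ depends only on $B$, $c_1$ and $C_1$.
\end{lemma}

\begin{proof}
For independent centered vectors $\eta_i\in\R^p$, put $L=\|\sum_i\eta_i\|_\infty$, $M=\max_i\|\eta_i\|_\infty$ and $\sigma^2=\max_j\sum_i\E[\eta_{ij}^2]$. Lemmas E.1 and E.2 of \cite{CCK17} give
\[
\E[L]\le C\bigl(\sigma\sqrt{\log p}+\E[M^2]^{1/2}\log p\bigr),\qquad
\P(L\ge2\E[L]+t)\le e^{-t^2/(3\sigma^2)}+C\E[M^3]/t^3.
\]
Take $\eta_i=X_ie_i-\E[Xe]$, $i\in I$. By H\"older's inequality, $\sigma^2\le C_Bn$ and $\E[M^3]^{1/3}\le C_Bn^{1/4}\sqrt{\log p}$. The claim follows with $t=\sqrt{n\log p}$, since $\log p=o(n^{1/4})$.
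\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $\E[v\mid X]=0$, $\E[v^2\mid X]\ge c_1$, $\E[v^4\mid X]\le C_1$ and $1\le s\le p^{1-c_1}$. For $I\in\mathcal I$, let $H_I(\tau)$ be the number of coordinates of $\sqrt{|I|}\,\En_I[Xv]$ that exceed $\tau$ in absolute value. There are nonrandom $\tau_n$, with $c\sqrt{\log p}\le\tau_n\le C\sqrt{\log p}$ for large $n$, such that for each $I\in\mathcal I$:
\begin{enumerate}
\item[(i)] $H_I(\tau_n)=O_P(s)$;
\item[(ii)] for each fixed $\delta\in(0,1)$, $H_I((1-\delta)\tau_n)\ge s\log^2p$ w.h.p.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\sim N(0,\Gamma)$ with $\Gamma=\E[v^2XX']$, whose eigenvalues lie in $[c,C]$. Let $H(\tau)$ be the number of $j$ with $|\zeta_j|>\tau$, and put $\nu(\tau)=\E[H(\tau)]$. Define $\tau_n$ by $\nu(\tau_n)=s$. The bounds on $\tau_n$ follow from Gaussian tail estimates and $1\le s\le p^{1-c_1}$.

We use Proposition 2.1 of \cite{CCK17}. Consider $m$ i.i.d.\ centered vectors $\eta_i$ with
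\[
\E[\eta_{ij}^2]\ge c,\qquad \E|\eta_{ij}|^3\le B,\qquad \E[\eta_{ij}^4]\le B^2,\qquad \E\|\eta_i\|_\infty^4\le2B^4.
\]
Then $m^{-1/2}\sum_i\eta_i$ and its Gaussian analogue assign to every hyperrectangle probabilities that differ by at most
\[
C\bigl(B^2\log^7(pm)/m\bigr)^{1/6}+C\bigl(B^2\log^3(pm)/\sqrt m\bigr)^{1/3}.
\]
For $\eta_i=X_iv_i$ we may take $B=C\sqrt{\log p}$, and the bound tends to zero by Assumption \ref{as:growth}.

Now mark each coordinate independently with probability $\pi$. Then $\E[(1-\pi)^{H_I(\tau)}]$ is the probability that no marked coordinate exceeds $\tau$ in absolute value. Given the marks, this event is a hyperrectangle. Hence
\begin{equation}\label{eq:thin}
\sup_{\pi\in(0,1),\ \tau>0}\bigl|\E[(1-\pi)^{H_I(\tau)}]-\E[(1-\pi)^{H(\tau)}]\bigr|\to0.
\end{equation}

For (i), take $\pi=1/(xs)$ with $x>1$. Then $\E[(1-\pi)^{H(\tau_n)}]\ge1-\pi s=1-1/x$. On the event $H_I(\tau_n)\ge xs$, we have $(1-\pi)^{H_I(\tau_n)}\le e^{-1}$. So \eqref{eq:thin} gives $\limsup_n\P(H_I(\tau_n)\ge xs)\le2/x$.

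For (ii), let $\tau=(1-\delta)\tau_n$. The standard normal tail satisfies $\bar\Phi(x+y)\le e^{-y^2/2}\bar\Phi(x)$ for $x,y\ge0$. Hence $\nu(\tau+1)\ge sp^{\epsilon}$ for large $n$, where $\epsilon>0$ depends on $\delta$.

Let $\Delta$ be the Euclidean distance from $\zeta$ to the cube $[-\tau,\tau]^p$. Then $\E[\Delta^2]\ge\nu(\tau+1)$, and $\mathrm{Var}(\Delta)\le C$ by the Gaussian Poincar\'e inequality. So $\Delta^2\ge sp^\epsilon/4$ w.h.p. Also, w.h.p.,
\[
\Delta^2\le H(\tau)\|\zeta\|_\infty^2\le CH(\tau)\log p.
\]
Thus $H(\tau)\ge csp^\epsilon/\log p$ w.h.p. With $\pi=1/(s\log^2p)$, this gives $\E[(1-\pi)^{H(\tau)}]\to0$. By \eqref{eq:thin}, the same holds for $H_I(\tau)$. Since $(1-\pi)^{1/\pi}\ge1/4$ for $\pi\le1/2$, we conclude that $H_I(\tau)\ge1/\pi$ w.h.p.
\end{proof}

\end{document}
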